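\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cy}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}

\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{On double cosets of finitely generated subgroups in residually finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a finitely generated residually finite group which acts sharply $2$-transitively on an infinite set, with point stabilizers free of rank $2$. More generally, the stabilizer can be any noncyclic torsion-free cubulated hyperbolic group. Thus a residually finite group can act faithfully on an infinite set with finitely generated stabilizers and finitely many orbits on pairs. This solves a problem going back to Cornulier.
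\end{abstract}

{\bf Key words:} residually finite group, double coset, sharply $2$-transitive action, cube complex, small cancellation

\medskip

{\bf AMS Mathematical Subject Classification:} 20E26, 20B22, 20F06, 20F65, 20F67

\section{Introduction}

By M.~Hall's theorem \cite{Ha}, a finitely generated subgroup of infinite index in a free group lies in infinitely many larger subgroups, and so it has infinitely many double cosets. In other words, a free group cannot act on an infinite set with finitely generated point stabilizers and finitely many orbits on pairs.

Actions with these two properties were studied by Cornulier \cite{C}, who showed that they govern the finite presentability of permutational wreath products. The faithful ones later became a source of simple groups, see \cite{BZ}, \cite{FKLZ}. The standard examples, such as Thompson's groups, are far from being residually finite. One can pull their actions back to residually finite groups by means of Wise's version of the Rips construction \cite{W1}, but then the action has an infinite kernel. The problem whether a residually finite group can have a {\it faithful} action of this kind goes back to \cite{C}, Section 4. We show that it can, and that the stabilizer may be a malnormal subgroup with just two double cosets.

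\begin{theorem}\label{main}
Let $H$ be a noncyclic torsion-free cubulated hyperbolic group, for example, a free group of rank $2$. Then $H$ is a malnormal subgroup of a residually finite group $G$ such that
$$G=H\cup HtH$$
for an involution $t$. So $G$ is finitely generated and acts sharply $2$-transitively on the infinite set of cosets of $H$.

Moreover, $G$ can be chosen so that a given homomorphism of $H$ onto a finite group of even order extends to a homomorphism of $G$ with torsion-free kernel.
\end{theorem}

Here a group is {\it cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. A subgroup $H\le G$ is {\it malnormal} if $H\cap xHx^{-1}=\{1\}$ for all $x\in G\setminus H$. An action is {\it sharply $2$-transitive} if it is regular on the ordered pairs of distinct points; such an action is faithful. Theorem \ref{main} is proved in Section \ref{lemmas}. In Section \ref{cors} we derive its consequences, among them a torsion-free solution of the same problem.

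\begin{cy}\label{tf}
There is a finitely generated, torsion-free, residually finite group acting faithfully on an infinite set so that the action on $2$-element subsets is regular and the point stabilizers are free of rank $3$.
\end{cy}

The first sharply $2$-transitive groups without nontrivial abelian normal subgroups were found by Rips, Segev and Tent \cite{RST}. Linear examples were given in \cite{GG} and \cite{AA}, finitely generated simple ones in \cite{AG}, and finitely generated virtually free ones in \cite{NS}. The simple examples have no nontrivial finite quotients, while the stabilizers in the virtually free examples cannot be finitely generated, by Hall's theorem.

We obtain $G$ as a limit of hyperbolic groups. As in \cite{AG}, we alternate free constructions (ours are those of \cite{RST}) with small cancellation quotients in the style of \cite{O}; the latter push the new generators of the stabilizer back into $H$. As in \cite{OO} and \cite{EJ}, a finite quotient chosen at one step is preserved at all later steps. To have enough finite quotients, we keep the groups cubulated and apply Agol's theorem. (Cubulated groups are also used inductively in \cite{F}, by means of the malnormal special quotient theorem.) The difficulty is that our relators lie almost entirely in $H$. They may run along hyperplanes, and then the cubulation criterion of Futer and Wise \cite{FW} does not apply. We overcome this in Lemma \ref{recub} by changing the cube complex so that no hyperplane is parallel to the axis of a given element. The new walls are assembled from pieces of old hyperplanes; for an earlier use of bent hyperplanes see \cite{FH}.

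\section{Preliminaries: cube complexes, walls, and fillings}

We refer to \cite{W2} for CAT(0) cube complexes. Distances and geodesics in such a complex $X$ are taken in its $1$-skeleton. A hyperplane $V$ splits the vertices into two {\it halfspaces}, and a path is geodesic if and only if it crosses no hyperplane twice. The {\it carrier} $N(V)$ is spanned by the edges dual to $V$. Halfspaces and carriers are convex, and finitely many pairwise intersecting convex sets have a common vertex (the Helly property). Two hyperplanes cross if and only if all four intersections of their halfspaces are nonempty.

Let a hyperbolic group $G$ act {\it geometrically}, i.e., properly and cocompactly, on $X$. After a subdivision, which we always make, no element of $G$ interchanges the two sides of a hyperplane. So the positive and negative sides of hyperplanes can be chosen $G$-invariantly. Also, every element of infinite order then has an {\it axis}, a geodesic line which it translates and on which its displacement is minimal \cite{Hag}. We fix an integer $\delta>0$ such that the Gromov products of vertices satisfy
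\begin{equation}\label{hyp}
(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta,\qquad d(p,[x,y])\le (x|y)_p+\delta .
\end{equation}
The stabilizer of a hyperplane acts cocompactly on its carrier, and so it is quasiconvex. Let us call a subgroup of $G$ {\it $R$-sparse} if the carriers of any two distinct hyperplanes from one of its orbits are at distance greater than $2R$.

\begin{lemma}\label{sep}
(a) The group $G$ is residually finite, and it has a subgroup of finite index which embeds in a right-angled Artin group. Quasiconvex subgroups of $G$, and products of two of them, are closed in the profinite topology.

(b) For every $R$, there is an $R$-sparse normal subgroup of finite index in $G$.
\end{lemma}

\proof Part (a) is due to Agol \cite{A} and Haglund--Wise \cite{HW}, and for products, to Minasyan \cite{M}. For a hyperplane $V$, the elements $g\notin\Stab(V)$ with $d(N(V),gN(V))\le 2R$ form finitely many double cosets of $\Stab(V)$. By (a), some subgroup of finite index contains $\Stab(V)$ and misses all of them. To obtain (b), intersect these subgroups over representatives $V$ of the $G$-orbits and take the normal core.
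\endproof

A {\it wall} is a partition of the vertices of $X$ into two nonempty parts. Its {\it frontier} is the set of edges joining the parts. A wall is {\it quasiconvex} if its frontier is a quasiconvex set on which the stabilizer of the wall has finitely many orbits. The first part of the next lemma is Sageev's construction (\cite{S}, see also \cite{HrW}), and the second one is Lemma 7.14 of \cite{W2}.

\begin{lemma}\label{walls}
(a) Let $\mathcal W$ be a union of finitely many $G$-orbits of quasiconvex walls. Assume that the number of walls from $\mathcal W$ separating two vertices $x,y$ tends to infinity with $d(x,y)$. Then $G$ acts geometrically on a CAT(0) cube complex whose hyperplane stabilizers are the stabilizers of the walls from $\mathcal W$.

(b) A hyperbolic group having a cubulated subgroup of finite index is cubulated.
\end{lemma}

Now let a hyperbolic group $K$ act freely and cocompactly on $X$. A {\it cubical presentation} consists of $X/K$ and local isometries $Y_i\to X/K$ of finitely many compact connected cube complexes. The universal covers of the $Y_i$ embed in $X$ as convex subcomplexes, which we call {\it lifts}. A {\it piece} of a lift $\widetilde Y$ of $Y_i$ is its intersection with another lift (of any $Y_j$), or with the carrier of a hyperplane disjoint from $\widetilde Y$. The condition $C'(\alpha)$ says that the diameters of these pieces are less than $\alpha\|Y_i\|$, where $\|Y_i\|$ is the length of a shortest essential closed path in $Y_i$. Let $N$ be the normal closure in $K$ of the subgroups $\pi_1Y_i$. The following statement combines Lemmas 3.3, 3.4 and Theorem 3.5 of \cite{FW}; part (a) comes from \cite{W2}.

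\begin{lemma}\label{FW}
Assume that the condition $C'(1/20)$ holds.

(a) The group $K/N$ is hyperbolic, and every $Y_i$ lifts to an embedding in $X/N$.

(b) Suppose also that every $Y_i$ deformation retracts to a closed path whose lifts are geodesic lines. Suppose that for every hyperplane $U$ of $Y_i$, the carrier of $U$ is embedded, its diameter is less than $\|Y_i\|/20$, and $Y_i\setminus U$ is contractible. Then $K/N$ is cubulated.
\end{lemma}

Finally, we need Dehn filling. We write $\ncl{\cdot}$ for the normal closure in the ambient group.

\begin{lemma}\label{fill}
Let $B$ be a malnormal quasiconvex subgroup of a hyperbolic group $E$. There is a finite set $S\subset B\setminus\{1\}$ such that for every $N_0\triangleleft B$ with $N_0\cap S=\emptyset$, the group $\overline E=E/\ncl{N_0}$ has the following properties.

(a) The group $B/N_0$ embeds in $\overline E$ as an undistorted subgroup, and it has finite intersections with its conjugates by the elements outside it.

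(b) Every element of finite order in $\overline E$ is conjugate into $B/N_0$ or is the image of an element of finite order.
\end{lemma}

\proof The group $E$ is hyperbolic relative to $B$ (\cite{B}, Theorem 7.11). By Theorem 1.1 of \cite{Os2}, for a suitable $S$, the group $B/N_0$ embeds in $\overline E$, and $\overline E$ is hyperbolic relative to it. This gives (a), see \cite{Os1}. By Theorem 7.19 of \cite{DGO}, we may also assume that every element of $\overline E$ acting elliptically on the relative Cayley graph has an elliptic preimage. An elliptic element of $E$ has finite order or is conjugate into $B$ \cite{Os1}, whence (b).
\endproof

\section{Main lemmas and proof of Theorem \ref{main}}\label{lemmas}

In the first three lemmas, $G$ is a hyperbolic group acting geometrically on a CAT(0) cube complex $X$. We start by showing that a connected union of convex sets is quasiconvex if few of the sets come close to any one point.

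\begin{lemma}\label{chain}
Let $m\ge 1$ and $Q=(2m+1)\delta$. Let $Z_1,\dots,Z_n$ be convex sets of vertices such that $Z_i\cap Z_{i+1}\ne\emptyset$ for $i<n$, and every ball of radius $4Q$ meets $Z_i$ for at most $m$ indices $i$. Then for all $x\in Z_1$, $y\in Z_n$ and every vertex $p$,
$$(x|y)_p\ge D-Q,\quad\mbox{where } D=\min_i d(p,Z_i).$$
\end{lemma}

\proof We induct on $n$. Call an index $i$ {\it near} if $d(p,Z_i)<D+Q$. Split $1,\dots,n$ into {\it blocks}, each of which is either a single near index or a maximal interval without near indices. If $u$ lies in the first set of a block and $v$ in the last one, then $(u|v)_p\ge D-\delta$. For a near index this follows from convexity and (\ref{hyp}). Any other block is shorter than $n$, since near indices exist, and the inductive hypothesis gives $(u|v)_p\ge (D+Q)-Q$.

Consider an interval $i,\dots,j$ made of at most $2m+1$ blocks. We choose a common vertex at each junction of two blocks and apply (\ref{hyp}) at most $2m$ times. This gives
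\begin{equation}\label{blocks}
(u|v)_p\ge D-\delta-2m\delta=D-Q\quad\mbox{for all } u\in Z_i,\ v\in Z_j .
\end{equation}
Suppose there are more than $m$ near indices. In the sets with the first $m+1$ of them, choose vertices $q_1,\dots,q_{m+1}$ at distance less than $D+Q$ from $p$. Then (\ref{blocks}) applies to $q_1$ and every $q_l$, so $d(q_1,q_l)<2(D+Q)-2(D-Q)=4Q$, contrary to the hypothesis. Hence there are at most $2m+1$ blocks in all, and (\ref{blocks}) applies to $x$ and $y$.
\endproof

\begin{lemma}\label{sparse}
Let $A$ be an axis of an element $h\in G$ of infinite order. There is a number $m$ such that for every integer $R>0$ and every vertex $p$, one can find a family $\mathcal S$ of hyperplanes with the following properties:

(a) $\mathcal S$ is invariant under a subgroup of finite index in $G$;

(b) every ball of radius $R$ meets the carriers of at most $m$ members of $\mathcal S$, and the ball of radius $R$ centered at $p$ meets none of them;

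(c) every translate $gA$, $g\in G$, crosses a member of $\mathcal S$.
\end{lemma}

\proof Fix a hyperplane $V_0$ crossed by $A$. The hyperplanes of $GV_0$ crossed by $A$ form finitely many $\langle h\rangle$-orbits. Let $V_0,g_1V_0,\dots,g_sV_0$ represent them, so that $g_i\notin\langle h\rangle\Stab(V_0)$. By Lemma \ref{sep}, there is a $1$-sparse normal subgroup $G_0$ of finite index with $g_i\notin G_0\langle h\rangle\Stab(V_0)$ for all $i$. The hyperplanes of $G_0V_0$ crossed by $A$ then have the form $h^jV_0$, and $A$ crosses all of them in the same direction.

Call the $G_0$-orbits of hyperplanes {\it colors}, and let $m$ be their number. Hyperplanes of the same color do not cross. Since $G_0$ is normal, for every $g\in G$ there is a color which $gA$ crosses, and always in the same direction.

Let $R$ and $p$ be given. Define the {\it level} $\ell(V)$ of a hyperplane $V$ of color $c$ as the signed number of hyperplanes of color $c$ crossed by a path from $p$ to a vertex on the negative side of $N(V)$. It does not depend on the path. Nor does it depend on the vertex, because two such vertices are separated only by hyperplanes crossing $V$. For $V$ and $V'$ of the same color $c$ and for $a\in G_0$, we have
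$$|\ell(V)|\le d(p,N(V))+1,\qquad |\ell(V)-\ell(V')|\le d(N(V),N(V'))+2,$$
$$\ell(aV)=\ell(V)+\varphi_c(a),$$
where $\varphi_c:G_0\to\mathbb Z$ is a homomorphism.

Choose an $R$-sparse normal subgroup $G_1\le G_0$ of finite index $e$ in $G$. Enumerate the $G_1$-orbits of hyperplanes by $1,\dots,M$, and let $\nu(V)$ be the number of the orbit of $V$. Put $L=2R+3$, and take a prime $q>\max\{L(M+1),e\tau\}$, where $\tau$ is the translation length of $h$. We set
$$\mathcal S=\{V:\ \ell(V)\equiv L\nu(V)\pmod q\}.$$
This family is preserved by every $a\in G_1$ for which all $\varphi_c(a)$ are divisible by $q$. So (a) holds.

Suppose $V,V'\in\mathcal S$ have the same color and their carriers meet one ball of radius $R$. Then $|\ell(V)-\ell(V')|<L$, and the congruences force $\nu(V)=\nu(V')$. Hence $V=V'$, since $G_1$ is $R$-sparse. If $d(p,N(V))\le R$, then $0<L\nu(V)-\ell(V)<q$, and so $V\notin\mathcal S$. This proves (b).

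Finally, let $gA$ cross a hyperplane $V$ of a color $c$ which it crosses in one direction only. Put $a=gh^eg^{-1}\in G_1$. Then $0<|\varphi_c(a)|\le e\tau<q$. The hyperplanes $a^jV$ are all crossed by $gA$, they have the same number $\nu$, and their levels take every value modulo $q$. So one of them is in $\mathcal S$.
\endproof

\begin{lemma}\label{recub}
For every element $h\in G$ of infinite order, there is a geometric action of $G$ on a CAT(0) cube complex in which no nontrivial power of $h$ stabilizes a hyperplane.
\end{lemma}

\proof Take $A$ and $m$ as in Lemma \ref{sparse} and put $Q=(2m+5)\delta$. The number of carriers meeting a ball of radius $Q$ is bounded; let $L$ be a larger integer. To every geodesic $\sigma$ of length $2L$ we will assign a wall.

Let $p$ be the midpoint of $\sigma$. The two halves of $\sigma$ cross hyperplanes $U_1$ and $U_2$ whose carriers are at distance greater than $Q$ from $p$. Take the family $\mathcal S$ given by Lemma \ref{sparse} for $p$ and $R=4Q+L$, and an $R$-sparse subgroup $G_*$ of finite index preserving $\mathcal S$. Put
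$$\mathcal S'=\mathcal S\cup G_*U_1\cup G_*U_2.$$
Every ball of radius $4Q$ meets the carriers of at most $m+2$ members of $\mathcal S'$, and all these carriers are at distance greater than $Q$ from $p$.

Let $T$ be the convex set of vertices that are not separated from $p$ by a member of $\mathcal S'$. Call $V\in\mathcal S'$ a {\it facet} if the convex set $Z_V=N(V)\cap T$ is nonempty, and denote by $V^{out}$ the halfspace of $V$ not containing $T$. For facets $V$ and $V'$,
\begin{equation}\label{facets}
V^{out}\cap V'^{out}\ne\emptyset\quad\mbox{implies}\quad Z_V\cap Z_{V'}\ne\emptyset .
\end{equation}
Indeed, let $V\ne V'$. An edge leaving $T$ through $V$ ends in $V^{out}\setminus V'^{out}$, and symmetrically for $V'$. So all four intersections of halfspaces are nonempty, $V$ crosses $V'$, and the Helly property applies to $N(V)$, $N(V')$ and $T$.

Consider the equivalence relation on facets generated by the condition $Z_V\cap Z_{V'}\ne\emptyset$. Let $U$ and $U'$ be the first members of $\mathcal S'$ crossed by the two halves of $\sigma$ as they leave $p$. Both are facets. Let $\mathcal C$ be the class of $U$, and put
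$$Z=\bigcup_{V\in\mathcal C}Z_V,\qquad W=\bigcup_{V\in\mathcal C}V^{out}.$$
We apply Lemma \ref{chain}, with $m+2$ in place of $m$, to chains of distinct facets. It shows that every vertex of a geodesic with endpoints in $Z$ is within distance $Q$ of $Z$. So $Z$ is quasiconvex. It also follows that $U'\notin\mathcal C$, because $p$ lies on a geodesic from $Z_U$ to $Z_{U'}$ and $d(p,Z)>Q$. By (\ref{facets}),
\begin{equation}\label{cut}
U^{out}\subset W,\qquad U'^{out}\cap W=\emptyset .
\end{equation}
The wall assigned to $\sigma$ is the partition into $W$ and its complement.

Let us check that this wall is quasiconvex. Consider an edge from $u\notin W$ to $v\in V^{out}$, where $V\in\mathcal C$; it is dual to $V$. If $u\notin T$, then the first member $V'$ of $\mathcal S'$ crossed by a geodesic from $p$ to $u$ is a facet with $u\in V'^{out}$. Hence $V'\notin\mathcal C$ and $v\in V^{out}\cap V'^{out}$, contrary to (\ref{facets}). So $u\in Z$. Conversely, every vertex of $Z$ is an endpoint of such an edge. Thus $Z$ is the set of those endpoints of frontier edges which are not in $W$. If $g\in G_*$ and $gZ\cap Z\ne\emptyset$, then $gT=T$ and $g\mathcal C=\mathcal C$, whence $gW=W$. Since $G_*$ has finitely many orbits of vertices, the stabilizer of the wall has finitely many orbits on the frontier.

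Suppose that $a=gh^ng^{-1}$, $n\ne0$, stabilizes the wall. Replacing $a$ by a power, we have $a\in G_*$ and $aZ=Z$. So for $z\in Z$, no member of $\mathcal S$ separates $z$ from $a^jz$. However, $gA$ crosses some $V\in\mathcal S$, and hence all $a^iV\in\mathcal S$. Therefore the number of members of $\mathcal S$ separating $z$ from $a^jz$ is unbounded, a contradiction.

There are finitely many $G$-orbits of geodesics of length $2L$. Let $\mathcal W$ consist of all translates of the walls assigned to their representatives. No nontrivial power of $h$ stabilizes a wall from $\mathcal W$. Let a geodesic contain consecutive subpaths $\sigma_1,\dots,\sigma_k$ of length $2L$. By (\ref{cut}), some wall from $\mathcal W$ separates the whole part of this geodesic preceding $\sigma_i$ from the whole part following it, the endpoints of $\sigma_i$ included. These $k$ walls are distinct, and each of them separates the endpoints of the geodesic. It remains to apply Lemma \ref{walls}(a).
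\endproof

Now we can add a relation that puts a given element into a given subgroup without leaving the class of cubulated groups.

\begin{lemma}\label{key}
Let $H$ be a noncyclic torsion-free malnormal subgroup of a cubulated hyperbolic group $E$. Let $\pi$ be a homomorphism of $E$ to a finite group such that $K=\ker\pi$ is torsion-free and $\pi(H)=\pi(E)$. Then for every $y\in E\setminus H$ and every finite set $S\subset E\setminus\{1\}$, there is $w\in H$ such that for $r=y^{-1}w$ we have

(a) $r\in K$ and $\ncl r\cap S=\emptyset$;

(b) the group $E/\ncl r$ is hyperbolic and cubulated.
\end{lemma}

\proof The maximal elementary subgroup of $E$ containing a nontrivial element of $H$ lies in $H$ by malnormality, so it is an infinite cyclic group $\langle h\rangle$. This subgroup is malnormal in $E$. Let $E$ act on the complex $X$ given for $h$ by Lemma \ref{recub}; its conclusion survives subdivision. Let $A$ be an axis of $h$, let $o$ be a vertex of $A$, and let $\tau$ be the translation length of $h$. We call the translates of $A$ {\it lines}. The stabilizer of the line $xA$ is $x\langle h\rangle x^{-1}$, and the stabilizers of distinct lines intersect trivially. Moreover,

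\medskip

$(*)$ {\it for every $\kappa$ there is $C$ such that the intersection of a line with the $\kappa$-neighborhood of another line, or of a carrier, has diameter at most $C$.}

\medskip

Indeed, suppose a long segment of $A$ stays near such a set $Z$. Then many of the translates $h^jZ$ meet a fixed ball around $o$. Only finitely many lines and carriers meet this ball, so a nontrivial power of $h$ stabilizes $Z$, which is impossible.

Choose $w_0\in H$ with $\pi(w_0)=\pi(y)$. Since $H$ is not virtually cyclic, there is also $b\in (H\cap K)\setminus\langle h\rangle$. Put $k=1000$, $c_1=y^{-1}w_0$, and $c_2=\dots=c_k=b$. For a large multiple $n$ of $[E:K]$, let
$$r=c_1h^{n_1}c_2h^{n_2}\cdots c_kh^{n_k},\qquad n_j=(k+j)n .$$
Then $r\in K\cap y^{-1}H$. Below, $O(1)$ denotes bounds independent of $n$, and ``close'' means within distance $O(1)$.

Extend $c_j$ and $n_j$ periodically to all $j\in\mathbb Z$. Define $x_j$ by $x_1=c_1$ and $x_{j+1}=x_jh^{n_j}c_{j+1}$, so that $x_{j+k}=rx_j$. Let $\sigma_j$ be the segment of the line $L_j=x_jA$ from $x_jo$ to $x_jh^{n_j}o$. Its length is between $\lambda=kn\tau$ and $2\lambda$, and its end is close to the beginning of $\sigma_{j+1}$. We have $L_j\ne L_{j+1}$, because $c_{j+1}\notin\langle h\rangle$. By $(*)$, the Gromov products $(x_{j-1}o|x_{j+1}o)_{x_jo}$ are $O(1)$.

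Hence the usual local-to-global principle for broken geodesics applies when $n$ is large. The element $r$ has infinite order, and its translation length is $\sum_{j=1}^k|\sigma_j|+O(1)\ge 1000\lambda$. Its axis $\gamma$ splits into consecutive subsegments, the $j$-th of which is at Hausdorff distance $O(1)$ from $\sigma_j$.

\medskip

{\bf Claim.} {\it Fix $\kappa$. Let $Z$ be a carrier, or $Z=g\gamma$ with $g\in E\setminus\langle r\rangle$. If $n$ is large enough, independently of $Z$, then the intersection of $\gamma$ with the $\kappa$-neighborhood of $Z$ has diameter at most $20\lambda$.}

\medskip

Otherwise three consecutive segments $\sigma_{j-1},\sigma_j,\sigma_{j+1}$ lie entirely close to $Z$. By $(*)$, $Z$ is not a carrier, so $Z=g\gamma$. Let $i\in\{j-1,j,j+1\}$. At most five of the segments $g\sigma_l$ come close to $\sigma_i$. So one of them, say $g\sigma_{i'}$, is close to a fifth of the vertices of $\sigma_i$, and $(*)$ gives $L_i=gL_{i'}$. The part of $g\gamma$ close to $gL_{i'}$ extends only by $O(1)$ beyond $g\sigma_{i'}$, by $(*)$ applied to $gL_{i'}$ and $gL_{i'\pm1}$. Therefore the whole of $\sigma_i$ is close to $g\sigma_{i'}$.

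Since $L_{j\pm1}\ne L_j$, we have $(j\pm1)'\ne j'$. Thus each endpoint of $\sigma_j$ is close both to $g\sigma_{j'}$ and to a different segment $g\sigma_{(j\pm1)'}$. This forces $\{(j-1)',(j+1)'\}=\{j'-1,j'+1\}$, and the endpoints of $\sigma_j$ are close to the two endpoints of $g\sigma_{j'}$. Hence $n_j=n_{j'}+O(1)$, and so $j\equiv j'\pmod k$. Multiplying $g$ on the right by a power of $r$, we may assume that $j'=j$. Then $g$ stabilizes $L_j$, and $g^2$ stabilizes both $L_j$ and $L_{j+1}$. So $g^2=1$, and $g=1$ because $\Stab(L_j)$ is infinite cyclic. This contradiction proves the claim.

\medskip

Fix $\rho\ge0$ and let $\widetilde Y$ be the convex hull of the $\rho$-neighborhood of $\gamma$. It lies in an $O(1)$-neighborhood of $\gamma$. To see this, let $z$ be a vertex of $\gamma$ nearest to a vertex $v$. If a hyperplane separates $v$ from $z$ and meets the $\rho$-neighborhood of $\gamma$, then its carrier, being convex, passes close to $z$. There are only $O(1)$ such hyperplanes. So if $d(v,z)$ is larger than that, some hyperplane separates $v$ from the entire neighborhood.

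Let $g_1=1,g_2,\dots,g_e$ be a transversal of $K$ in $E$. The compact complexes $Y_i=g_i\widetilde Y/\langle g_irg_i^{-1}\rangle$ define a cubical presentation over $X/K$. Its group is $K/N$, where $N=\ncl r$ is the normal closure in $E$. The lifts are the translates $g\widetilde Y$, $g\in E$, and by the claim, they are distinct for distinct cosets $g\langle r\rangle$. The claim also shows that for large $n$, the intersection of a lift with another lift or with any carrier has diameter at most $21\lambda$. Since $\|Y_i\|\ge1000\lambda$, the condition $C'(1/20)$ holds.

First take $\rho$ so large that $\widetilde Y$ contains $o$ and all the vertices $so$, $s\in S$. This $\rho$ does not depend on $n$, since $o$ is an endpoint of $\sigma_0$. If $s\in S\cap N$, then $o$ and $so$ have the same image in $X/N$, and by Lemma \ref{FW}(a), $so=r^jo$ for some $j$. For large $n$ this gives $j=0$. Then $s=1$, because $K$ acts freely. So (a) holds.

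Now take $\rho=0$. The embedding of $\gamma/\langle r\rangle$ in $Y_1$ is a homotopy equivalence, so $Y_1$ deformation retracts to this closed path. Every hyperplane $\widetilde U$ of $\widetilde Y$ crosses $\gamma$, and its carrier in $\widetilde Y$ has diameter at most $21\lambda<\|Y_1\|/20$. Hence this carrier is disjoint from its translates by the nontrivial powers of $r$, and it embeds in $Y_1$. The hyperplanes $r^j\widetilde U$ are pairwise disjoint and cross $\gamma$ one after another. So the complement in $Y_1$ of the image of $\widetilde U$ is homeomorphic to the region of $\widetilde Y$ between $\widetilde U$ and $r\widetilde U$. This region is convex in the CAT(0) metric, and therefore contractible. The same applies to every $Y_i$. By Lemma \ref{FW}, the group $K/N$ is hyperbolic and cubulated. So is $E/N$, by Lemma \ref{walls}(b).
\endproof

From now on, every ambient group has a distinguished involution $t$, and we keep the names of elements when passing to quotients. Call a pair $(G,H)$ {\it admissible} if

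\begin{itemize}
\item $G$ is a cubulated hyperbolic group in which every nontrivial element of finite order is conjugate to $t$;
\item $H$ is a noncyclic, torsion-free, malnormal, quasiconvex subgroup of $G$.
\end{itemize}

A homomorphism $\pi$ of $G$ to a finite group is {\it good} for this pair if $\pi(t)\ne1$ and $\pi(H)=\pi(G)$. Its kernel is then torsion-free.

The construction in the next lemma is due to Rips, Segev and Tent \cite{RST}. We include a proof, since we need additional properties.

\begin{lemma}\label{enlarge}
Let $\pi$ be good for an admissible pair $(G,H)$, and let $g\in G$, $g\notin H\cup HtH$. Then there is an admissible pair $(E,B)$ such that

(a) $G\le E=\langle G,B\rangle$, and $\pi$ extends to $E$ with the same image;

(b) $B$ is the free product of $H$ and a free group of rank $1$ or $2$;

(c) $g\in BtB$.
\end{lemma}

\proof If $g^{-1}=agb$ with $a,b\in H$, then $(ga)^2=b^{-1}a\in H$, and so $(ga)^2=1$ by malnormality. We may replace $g$ by $ga$. So it suffices to consider two cases.

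{\it Case 1:} $g^{-1}\notin HgH$. Put $C=C'=\{1\}$ and $E=G*\langle f\rangle$.

{\it Case 2:} $g$ is an involution. Put $C=\langle t\rangle$, $C'=\langle g\rangle$, and $E=\langle G,f\mid f^{-1}tf=g\rangle$.

In both cases let $f'=tfg^{-1}$ and $B=\langle H,f,f'\rangle$. Note that $f'=f$ in Case 2. Property (c) holds since $g=f'^{-1}tf$.

The group $E$ is an HNN extension of $G$ over a finite subgroup. So it is hyperbolic, and its elements of finite order are conjugate into $G$. We set $\pi(f)=1$ in Case 1, and $\pi(f)=\pi(x)$ in Case 2, where $x\in G$ and $g=x^{-1}tx$. This gives (a). The kernel of the extended homomorphism is a free product of finitely many copies of the original kernel and a free group of finite rank. It is cubulated, and so is $E$ by Lemma \ref{walls}(b).

Let $\mathcal T$ be the Bass--Serre tree of $E$, let $v$ be the vertex fixed by $G$, let $e$ be the edge directed from $v$ to $fv$, and put $e'=f^{-1}e$. The edges leaving $v$ are $ze$, $z\in G/C$, and the edges entering $v$ are $ze'$, $z\in G/C'$. The vertices $fv$, $f'v$, $f^{-1}v$, $f'^{-1}v$ are joined to $v$ by $e$, $te$, $e'$, $ge'$, respectively. These edges (four in Case 1, two in Case 2) lie in distinct $H$-orbits and have trivial stabilizers in $H$.

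Consequently, a reduced word $h_0y_1h_1\cdots y_nh_n$ with $h_i\in H$ and $y_i\in\{f^{\pm1},f'^{\pm1}\}$ traces a path of length $n$ without backtracking in $\mathcal T$. This proves (b) and shows that $B\cap G=H$. It also shows that the edges at $v$ of the subtree $\mathcal T_B$ spanned by $Bv$ are
$$ze,\ \ z\in D=H\cup Ht,\qquad\mbox{and}\qquad ze',\ \ z\in D'=H\cup Hg .$$

The substitution $f'=tfg^{-1}$ turns the above word into a reduced word of the HNN extension, whose syllables differ from the $h_i$ by factors of bounded length. Include $t$ and $g$ in a finite generating set of $G$. Then a shortest word in these generators and $f$ representing the same element is reduced too, so its syllables differ from ours only by factors from $C\cup C'$. Thus $n+\sum|h_i|_G$ is bounded linearly by the length of the element in $E$. Since $H$ is undistorted in $G$, the subgroup $B$ is undistorted, and hence quasiconvex, in $E$.

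It remains to prove that $B$ is malnormal. Suppose $1\ne u\in B\cap xBx^{-1}$, where $x\notin B$. The element $u$ has infinite order, so it has either a unique fixed vertex or an axis in $\mathcal T$, and this vertex or axis lies in $\mathcal T_B\cap x\mathcal T_B$. To examine a common vertex of the two subtrees, we may conjugate $u$ by an element of $B$ and change $x$ within $BxB$ so that this vertex is $v$ and $x\in G\setminus H$. If $u$ fixes it, then $u\in H\cap xHx^{-1}=\{1\}$. So $u$ has an axis; let $v$ be on it.

If the two subtrees share an edge leaving $v$, then $D\cap xD\ne\emptyset$, whence $x\in HtH$. The shared edges entering $v$ correspond to the $C'$-cosets in
$$D'\cap xD'=(H\cap xHg)\cup(Hg\cap xH).$$
By malnormality, each of the two sets on the right has at most one element. They are nonempty only if $x\in Hg^{-1}H$ and $x\in HgH$, respectively. So in Case 1 at most one of them is nonempty, and in Case 2 their union is at most one $C'$-coset. Thus at most one shared edge enters $v$. If there is one, then no shared edge leaves $v$, because $g^{\pm1}\notin HtH$. Therefore, at every vertex of the axis, both edges of the axis leave that vertex. This is absurd.
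\endproof

\begin{lemma}\label{step}
Let $\pi$ be good for an admissible pair $(G,H)$, and let $g\in G$. Then $G$ has a quotient $\overline G$ such that $H$ embeds in $\overline G$, the pair $(\overline G,H)$ is admissible, $\pi$ factors through $\overline G$, and $g\in H\cup HtH$ in $\overline G$.
\end{lemma}

\proof We may assume that $g\notin H\cup HtH$. Take $(E,B)$ from Lemma \ref{enlarge} and write $B=B_0*\langle y\rangle$, where $B_0$ is $H$ or the free product of $H$ and an infinite cyclic group. Being a free factor of $B$, the subgroup $B_0$ is malnormal in $E$. Let $S$ be the set given for $(E,B)$ by Lemma \ref{fill}. Apply Lemma \ref{key} to $E$, $B_0$, $\pi$, $y$ and $S$. We get $r=y^{-1}w$ with $w\in B_0$ such that $\overline E=E/\ncl r$ is a cubulated hyperbolic group through which $\pi$ factors. In particular, $t\ne1$ in $\overline E$.

The normal closure $N_0$ of $r$ in $B$ misses $S$, and $B_0$ maps isomorphically onto $B/N_0$. By Lemma \ref{fill}(a), $B_0$ embeds in $\overline E$ as a quasiconvex subgroup, which is malnormal because it is torsion-free. By Lemma \ref{fill}(b), every nontrivial element of finite order in $\overline E$ is conjugate to $t$. So the pair $(\overline E,B_0)$ is admissible, and $B_0$ is the image of $B$.

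If $B_0\ne H$, we repeat this step once more. In the resulting group $\overline G$, the image of $B$ is $H$. Hence $G$ maps onto $\overline G$, and $g\in HtH$ in $\overline G$.
\endproof

\begin{lemma}\label{finite}
Let $\pi$ be good for an admissible pair $(G,H)$, where $G=\langle H,t\rangle$, and let $1\ne g\in G$. Then there is a good homomorphism $\pi'$ with $\ker\pi'\le\ker\pi$ and $\pi'(g)\ne1$.
\end{lemma}

\proof Apply Lemma \ref{key} with $y=t$ and $S=\{g\}$. We obtain a cubulated hyperbolic quotient of $G$ onto which $H$ maps, through which $\pi$ factors, and in which $g\ne1$. By Lemma \ref{sep}(a), this quotient has a homomorphism $\psi$ to a finite group with $\psi(g)\ne1$. Take $\pi'=(\pi,\psi)$, regarded as a homomorphism of $G$.
\endproof

\medskip

{\bf Proof of Theorem \ref{main}.} By Lemma \ref{sep}(a), a subgroup of finite index in $H$ embeds in a right-angled Artin group, and so it maps onto $\mathbb Z$. Hence $H$ has finite quotients of even order. Let $\pi_0$ be any homomorphism of $H$ onto one of them. Put $G_0=H*\langle t\mid t^2=1\rangle$, and extend $\pi_0$ by sending $t$ to an involution. The pair $(G_0,H)$ is admissible, and $\pi_0$ is good for it.

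Let $g_1,g_2,\dots$ list the elements of $G_0$. Given $G_{i-1}$ and $\pi_{i-1}$, we apply Lemma \ref{step} to $g_i$ and obtain a quotient $G_i$ of $G_{i-1}$. If $g_i=1$ in $G_i$, we put $\pi_i=\pi_{i-1}$. Otherwise Lemma \ref{finite} gives a good homomorphism $\pi_i$ of $G_i$ with $\ker\pi_i\le\ker\pi_{i-1}$ and $\pi_i(g_i)\ne1$. Let $G$ be the direct limit of the epimorphisms $G_0\to G_1\to\cdots$.

Every $\pi_i$ factors through all $G_j$, $j\ge i$, and hence through $G$. If $g_i\ne1$ in $G$, then $g_i\ne1$ in $G_i$, and so $\pi_i(g_i)\ne1$. Thus $G$ is residually finite.

An equality of words that holds in $G$ holds in some $G_i$. Therefore $H$ embeds in $G$ as a malnormal subgroup, and every nontrivial element of finite order in $G$ is conjugate to $t$. Since $\pi_0(t)\ne1$, the element $t$ is an involution and the kernel of $\pi_0$ in $G$ is torsion-free. By construction, $G=H\cup HtH$, and $t\notin H$ because $H$ is torsion-free.

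So the action of $G$ on the cosets of $H$ is $2$-transitive. The stabilizer of two distinct points is trivial by malnormality. In particular, the infinite group $H$ acts regularly on the cosets other than $H$, and the set of cosets is infinite.
$\Box$

\section{Corollaries for permutation groups}\label{cors}

{\bf Proof of Corollary \ref{tf}.} Apply Theorem \ref{main} to a free group $H$ of rank $2$ and a homomorphism of $H$ onto a group of order $2$. The kernel $K$ of its extension to $G$ is finitely generated, torsion-free and residually finite. It is transitive on the cosets of $H$, since $G=HK$, and the stabilizer $H\cap K$ is free of rank $3$.

The group $K$ has index $2$, so it acts freely and with two orbits on the ordered pairs of distinct points. An element of $G$ that interchanges two points is an involution, and so it is not in $K$. Hence the pairs $(x,y)$ and $(y,x)$ lie in different $K$-orbits. This means that $K$ is regular on $2$-element subsets.
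$\Box$

\medskip

Sharply $2$-transitive groups are the affine groups of {\it near-domains}. The point stabilizer is the multiplicative group of the near-domain, and the near-domain is a near-field exactly when the group has a nontrivial abelian normal subgroup (see \cite{K}).

\begin{cy}\label{near}
Let $G$ and $H$ be as in Theorem \ref{main}.

(a) $H$ is a maximal subgroup of $G$, and it maps onto every proper quotient of $G$.

(b) $G$ has no nontrivial abelian normal subgroups. So every noncyclic torsion-free cubulated hyperbolic group is the multiplicative group of a near-domain which is not a near-field.
\end{cy}

\proof The action of $G$ is faithful and primitive. Hence $H$ is maximal, and every nontrivial normal subgroup $N$ is transitive, that is, $G=HN$. If $N$ is abelian, then it is regular, and $H$ permutes $N\setminus\{1\}$ transitively by conjugation. Then $N$ is an infinite minimal normal subgroup, which a residually finite group cannot have.
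\endproof

Part (b) applies, in particular, to free groups of finite rank at least $2$ and to the fundamental groups of closed hyperbolic surfaces.

\begin{rk}
The groups $G$ constructed here are not finitely presented. Otherwise $G=G_i$ for some $i$, and the quasiconvex subgroup $H$ would be closed in the profinite topology by Lemma \ref{sep}(a), whereas it is dense by Corollary \ref{near}(a).

We do not know whether a {\it finitely presented} residually finite group, a hyperbolic group, or a linear group can act faithfully on an infinite set with finitely generated stabilizers and finitely many orbits on pairs. An obstruction of a related kind, involving higher finiteness properties of the stabilizers, is proved in \cite{FKLZ}.
\end{rk}

\begin{thebibliography}{99}

\bibitem{A} Agol I., The virtual Haken conjecture (with an appendix by I.~Agol, D.~Groves and J.~Manning), Doc. Math. 18 (2013), 1045--1087.

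\bibitem{AA} Amelio M. and Andr\'e S., Non-split sharply $2$- and $3$-transitive groups in $SL_n(\mathbb Z)$, arXiv:2604.07001.

\bibitem{AG} Andr\'e S. and Guirardel V., Finitely generated simple sharply $2$-transitive groups, arXiv:2212.06020.

\bibitem{BZ} Belk J. and Zaremsky M.C.B., Twisted Brin--Thompson groups, Geom. Topol. 26 (2022), 1189--1223.

\bibitem{B} Bowditch B.H., Relatively hyperbolic groups, Internat. J. Algebra Comput. 22 (2012), no.~3, 1250016.

\bibitem{C} de Cornulier Y., Finitely presented wreath products and double coset decompositions, Geom. Dedicata 122 (2006), 89--108.

\bibitem{DGO} Dahmani F., Guirardel V. and Osin D., Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces, Mem. Amer. Math. Soc. 245 (2017), no.~1156.

\bibitem{EJ} Ershov M. and Jaikin-Zapirain A., Groups of positive weighted deficiency and their applications, J. Reine Angew. Math. 677 (2013), 71--134.

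\bibitem{FH} Fioravanti E. and Hagen M., Deforming cubulations of hyperbolic groups, J. Topol. 14 (2021), 877--912.

\bibitem{F} Fournier-Facio F., Profinite isomorphisms, stable commutator length, and fixed point properties, arXiv:2603.12095.

\bibitem{FKLZ} Fournier-Facio F., Kropholler P.H., Lyman R.A. and Zaremsky M.C.B., Finiteness properties of stabilisers of oligomorphic actions, arXiv:2506.02319.

\bibitem{FW} Futer D. and Wise D.T., Cubulating random quotients of hyperbolic cubulated groups, Trans. Amer. Math. Soc. Ser. B 11 (2024); arXiv:2106.04497.

\bibitem{GG} Glasner Y. and Gulko D.D., Non-split linear sharply $2$-transitive groups, arXiv:1608.04085.

\bibitem{Hag} Haglund F., Isometries of CAT(0) cube complexes are semi-simple, Ann. Math. Qu\'ebec 47 (2023), 249--261.

\bibitem{HW} Haglund F. and Wise D.T., Special cube complexes, Geom. Funct. Anal. 17 (2008), 1551--1620.

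\bibitem{Ha} Hall M., Jr., Coset representations in free groups, Trans. Amer. Math. Soc. 67 (1949), 421--432.

\bibitem{HrW} Hruska G.C. and Wise D.T., Finiteness properties of cubulated groups, Compos. Math. 150 (2014), 453--506.

\bibitem{K} Kerby W., On Infinite Sharply Multiply Transitive Groups, Vandenhoeck \& Ruprecht, G\"ottingen, 1974.

\bibitem{M} Minasyan A., Separable subsets of GFERF negatively curved groups, J. Algebra 304 (2006), 1090--1100.

\bibitem{NS} de la Nuez Gonz\'alez J. and Sullivan R., Two generalisations of sharp $k$-transitivity, arXiv:2502.11166.

\bibitem{O} Olshanskii A.Yu., On residualing homomorphisms and $G$-subgroups of hyperbolic groups, Internat. J. Algebra Comput. 3 (1993), 365--409.

\bibitem{OO} Olshanskii A.Yu. and Osin D.V., Large groups and their periodic quotients, Proc. Amer. Math. Soc. 136 (2008), 753--759.

\bibitem{Os1} Osin D.V., Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems, Mem. Amer. Math. Soc. 179 (2006), no.~843.

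\bibitem{Os2} Osin D.V., Peripheral fillings of relatively hyperbolic groups, Invent. Math. 167 (2007), 295--326.

\bibitem{RST} Rips E., Segev Y. and Tent K., A sharply $2$-transitive group without a non-trivial abelian normal subgroup, J. Eur. Math. Soc. 19 (2017), 2895--2910.

\bibitem{S} Sageev M., Codimension-$1$ subgroups and splittings of groups, J. Algebra 189 (1997), 377--389.

\bibitem{W1} Wise D.T., A residually finite version of Rips's construction, Bull. London Math. Soc. 35 (2003), 23--29.

\bibitem{W2} Wise D.T., The Structure of Groups with a Quasiconvex Hierarchy, Ann. of Math. Studies 209, Princeton Univ. Press, 2021.

\end{thebibliography}
\end{document}
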